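# Stable fluctuations of the directed polymer partition function beyond the $L^2$ region

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the scaling limit of the fluctuations of the directed polymer in dimension $d\ge3$ for every $\beta\in[\beta_2,\beta_c)$, where $\beta_2$ is the $L^2$ threshold and $\beta_c$ the critical point. For $\beta>\beta_2$ the fluctuations are stable and totally skewed, and the partition function field and its logarithm converge to the additive heat equation driven by stable noise. At $\beta_2$ they are Gaussian, with a $\sqrt{\log n}$ correction. The main step is a renewal theorem, which gives the exact tail $\mathbb P(W_\infty>u)\sim Cu^{-\alpha}$ in the whole weak disorder phase, including $\beta_c$.

## 1. Introduction

Let $d\ge3$. Let $\omega_z$, $z=(t,x)\in\mathbb N\times\mathbb Z^d$, be i.i.d. and non-constant, with $\lambda(\beta)=\log\mathbb Ee^{\beta\omega_z}<\infty$ for all $\beta\in\mathbb R$. For $\beta>0$, put $\xi_z=e^{\beta\omega_z-\lambda(\beta)}$ and
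$$W_n(t,x)=E\Big[\prod_{i=1}^n\xi_{t+i,x+S_i}\Big],\qquad Z_n(x)=E\Big[\prod_{i=1}^n\xi_{i,S_i};\,S_n=x\Big],$$
where $S$ is simple random walk. Write $W_n(x)=W_n(0,x)$ and $W_n=W_n(0)$.

The martingale $W_n$ has a positive limit $W_\infty$ (*weak disorder*) exactly when $\beta\le\beta_c$ [CY, JL2]. It is bounded in $L^2$ exactly when $\beta<\beta_2$, and $\beta_2<\beta_c$ whenever $\beta_2<\infty$ [BS, BT]. The integrability exponent, often written $p^*$, is
$$\alpha=\alpha(\beta)=\sup\{q:\ \sup_n\mathbb EW_n^q<\infty\}.$$

### Previous results

For $\beta<\beta_2$, Cosco and Nakajima [CN], extending Comets and Liu [CL], proved that $n^{(d-2)/4}(W_\infty-W_n)/W_n$ is asymptotically Gaussian. In the same region the fields $W_n(\cdot)$ and $\log W_n(\cdot)$, which are discretized solutions of the stochastic heat and KPZ equations, have Edwards–Wilkinson limits [LZ, CNN]. The paper [CN] asks what happens at and beyond $\beta_2$. The best results there are the following.

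* Junk [J1] showed that diffusive spatial averages of $W_n(\cdot)-1$ have size $n^{-\frac d2+\frac{d+2}{2\alpha}+o(1)}$. This was extended to general environments in [JL1].
* Junk and Lacoin [JL1] proved that $\mathbb P(W_\infty>u)\asymp u^{-\alpha}$.
* The local limit theorem holds throughout weak disorder [J2, JL3].
* Junk and Nakajima [JN] showed, under additional assumptions, that the two fields have equivalent fluctuations.

A stable limit was predicted in [J1]; see also [CSZ]. Both the exact order of the fluctuations and the existence of a limit were open.

### New results

**Theorem A.** *If weak disorder holds at $\beta>0$, there is $C_\beta\in(0,\infty)$ such that $\mathbb P(W_\infty>u)\sim C_\beta u^{-\alpha}$ as $u\to\infty$.*

**Theorem B.** *The exponent $\alpha(\beta)$ is strictly decreasing on the weak disorder phase. Hence $1+\frac2d<\alpha<2$ for $\beta_2<\beta<\beta_c$.*

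Theorem B was known for finitely supported environments [J2]. The inequality $\alpha>1+\frac2d$ for $\beta<\beta_c$ in general environments is announced in [JL3].

For $\beta\in[\beta_2,\beta_c)$, set $N=n^{1+d/2}$ and define $b_n$ and $\Lambda$ as follows.

* If $\beta>\beta_2$, then $b_n=N^{1/\alpha}$ and
$$\Lambda(\theta)=c_\beta\int_0^\infty(e^{i\theta y}-1-i\theta y)\frac{\alpha\,dy}{y^{1+\alpha}},\qquad c_\beta=\frac{\mathbb E[\xi^\alpha]\,C_\beta^2}{G_\beta}.$$
Here $G_\beta=\lim_{u\to\infty}u^\alpha\sum_{n,x}\mathbb P(Z_n(x)>u)$. We show in Section 6 that this limit exists in $(0,\infty)$.
* If $\beta=\beta_2$, so that $\alpha=2$, then $b_n=\sqrt{N\log n}$ and $\Lambda(\theta)=-\sigma^2\theta^2/2$, with $\sigma^2=(1+\frac d2)C_{\beta_2}\operatorname{Var}\xi$.

Let $\mathcal L$ be the stable (respectively Gaussian) white noise on $(0,\infty)\times\mathbb R^d$ with $\mathbb Ee^{i\mathcal L(g)}=\exp\int\Lambda(g)\,dt\,dx$ for $g\in L^\alpha$. Let $\rho_t(x)=(d/2\pi t)^{d/2}e^{-d|x|_2^2/2t}$, and put
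$$a_n=\frac{n^{d/2}}{b_n}=\begin{cases}n^{\frac d2-\frac{d+2}{2\alpha}},&\beta_2<\beta<\beta_c,\\ n^{\frac{d-2}4}/\sqrt{\log n},&\beta=\beta_2.\end{cases}$$

**Theorem C (main result).** *Let $\beta\in[\beta_2,\beta_c)$.*

*(i) Both $a_n(W_\infty-W_n)/W_n$ and $a_n(\log W_\infty-\log W_n)$ converge in law to the non-degenerate $\alpha$-stable variable*
$$X=2^{1-1/\alpha}\,\mathcal L(\mathbf 1_{t>1}\,\rho_t).$$
*The convergence is mixing: it also holds conditionally on any event of positive probability. In particular $a_n(W_\infty-W_n)\Rightarrow W_\infty X$, with $X$ independent of $W_\infty$.*

*(ii) Let $f\in C_c(\mathbb R^d)$, $0\le s<T\le\infty$ and $U_n(x)=W_{\lfloor nT\rfloor-\lfloor ns\rfloor}(\lfloor ns\rfloor,x)$. Then*
$$\frac1{b_n}\sum_xf\Big(\frac x{\sqrt n}\Big)(U_n(x)-1)\quad\text{and}\quad\frac1{b_n}\sum_xf\Big(\frac x{\sqrt n}\Big)\big(\log U_n(x)-\mathbb E\log U_n(x)\big)$$
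*differ by $o(1)$ in probability. They converge in law to $\mathcal L(\mathbf 1_{s<t<T}\,\rho_{t-s}*f)$, jointly for finitely many $(f,s,T)$.*

After reversing time, the limit in (ii) solves $\partial_t\mathcal U=\frac1{2d}\Delta\mathcal U+\dot{\mathcal L}$. For $T=\infty$ and $\beta>\beta_2$ it is a stable analogue of the Gaussian free field. We do not determine the fluctuations at $\beta=\beta_c$ itself.

**Method.** We view the polymer as a product of i.i.d. positive operators on $\ell^1(\mathbb Z^d)$, so Theorem A is an infinite-dimensional relative of Kesten's theorem [K]. We first show that a polymer whose mass becomes large lies near a compact set, up to translation and scaling. This sharpens a localization idea from [J1, JL1]. Compactness permits a maximum principle of Choquet–Deny type, modelled on Feller's proof of the renewal theorem [F, Ch. XI]. Applying the resulting renewal theorem to two different functionals gives the tail of a block sum, and summing independent blocks gives the stable noise.

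## 2. Notation and quoted results

Let $P$ be the transition matrix of $S$, let $p_t(x)=P^t(0,x)$, and put $\eta_z=\xi_z-1$ and $W^*=\sup_nW_n$. Let $\mathcal F_n$ be generated by the environment up to time $n$. We write $|x|$ for graph distance, $\|\cdot\|$ for the norm of $\ell^1(\mathbb Z^d)$, and $\|\cdot\|_q$ for the norm of $L^q(\mathbb P)$. Constants $c,C$ may change from line to line.

Let $\mathcal M$ be the closed set of nonnegative $\mu\in\ell^1(\mathbb Z^d)$ supported on a single parity class. Consider the Markov chain on $\mathcal M$ given by
$$\mu_0=\mu,\qquad\mu_{n+1}(y)=\xi_{n+1,y}\,(\mu_nP)(y).$$
It is linear in $\mu$, and $\mu=\delta_0$ gives $Z_n$. We write $Z^x_n$ when $\mu=\delta_x$. The mass $\|\mu_n\|=\sum_x\mu(x)W_n(x)$ is a martingale with limit $W^\mu=\sum_x\mu(x)W_\infty(x)$. Set
$$\tau_v=\inf\{n\ge0:\|\mu_n\|\ge v\},\qquad\text{with }\mu_{\tau_v}:=0\text{ if }\tau_v=\infty.$$

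We use two results on polymers in weak disorder.

**(I1)** [JL1, Section 2]. We have $1+\frac2d\le\alpha<\infty$ and $\alpha(\beta_2)=2$. Each of $W_\infty$, $W^*$ and $\sup_{n,x}Z_n(x)$ has tail $\asymp u^{-\alpha}$ as $u\to\infty$.

**(I2)** [JL3, Corollary 3]. For $1\le q<\alpha$ we have $\|Z_n(x)\|_q\le C\bar p_n(x)$, where $\bar p_n(x)=n^{-d/2}e^{-|x|^2/(Cn)}$.

We need (I2) only for $1+\frac2d<q<\alpha\le2$, where it also follows from [J2, Theorem 1.1] and Hölder's inequality.

For martingale differences $D_i$ we use two inequalities.

**(M1)** $\mathbb E|\sum D_i|^q\le2\sum\mathbb E|D_i|^q$ for $1\le q\le2$ [vBE].

**(M2)** If $1<\alpha<2$ and $\mathbb P(|D_i|>w)\le c_iw^{-\alpha}$ for all $w>0$, then $\mathbb P(\max_k|\sum_{i\le k}D_i|>w)\le Cw^{-\alpha}\sum c_i$.

To prove (M2), split $D_i$ at $|D_i|=w$ and recentre both parts conditionally. Bound the small parts by Doob's $L^2$ inequality and the large parts in $L^1$.

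The identity $\prod_i\xi_i-1=\sum_t\eta_t\prod_{i>t}\xi_i$ gives
$$W_n(s,x)-1=\sum_{s<t\le s+n}\sum_yp_{t-s}(y-x)\,\eta_{t,y}\,W_{s+n-t}(t,y).\tag{2.1}$$
The summands are martingale differences when sites are listed by decreasing time.

Put $\kappa_q=\frac d2(q-1)-1$. For $1+\frac2d<q<\alpha\le2$ we have $\kappa_q>0$, and (I2), Jensen's inequality and (M1) give
$$\sum_x\mathbb E\mu_n(x)^q\le C\|\mu\|^q(1+n)^{-1-\kappa_q},\qquad\mathbb E|W_\infty-W_n|^q\le C(1+n)^{-\kappa_q}.\tag{2.2}$$
In this range (2.1) extends to $n=\infty$, with convergence in $L^q$.

## 3. A large partition function is localized

In Sections 3–5 we assume only weak disorder. Fix $q,r$ with $1<q<\alpha<r<2q$. For $L\le\infty$ define
$$\Pi_L(\mu)=\sup_{0<w\le1}w^r\,\mathbb P(\tau_w<L).$$

**Lemma 1.** *If $\|\mu\|<v\le1$, then $\mathbb E[\|\mu_{\tau_v}\|^{2q};\tau_v<L]\le Cv^{2q-r}\Pi_L(\mu)$. Consequently, by scaling, $\mathbb E\|\mu_{\tau_v}\|^{2q}\le C(v+\|\mu\|)^{2q}$ for all $\mu$ and $v$.*

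*Proof.* Let $\Delta_n=\|\mu_{n+1}\|-\|\mu_n\|=\sum_y(\mu_nP)(y)\eta_{n+1,y}$ and $I_n=\sum_y(\mu_nP)(y)^2$. On $\{\|\mu_n\|\le1\}$,
$$\mathbb E[|\Delta_n|^{2q}\mid\mathcal F_n]\le CI_n^q\le CI_n\le C\,\mathbb E[e^{-\|\mu_{n+1}\|}-e^{-\|\mu_n\|}\mid\mathcal F_n].$$
The first inequality is Marcinkiewicz–Zygmund. The last holds because $\log\mathbb Ee^{-s\eta}\ge cs^2$ for $s\in[0,1]$. Since $e^{-\|\mu_n\|}$ is a submartingale in $[0,1]$, we obtain $\mathbb E\sum_n|\Delta_n|^{2q}\mathbf 1_{\|\mu_n\|\le1}\le C$ for every initial state. By scaling and the strong Markov property, for $w\le1$,
$$\mathbb E\Big[\sum_{\tau_w\le n<\tau_{2w}}|\Delta_n|^{2q};\ \tau_w<L\Big]\le Cw^{2q}\,\mathbb P(\tau_w<L)\le Cw^{2q-r}\Pi_L(\mu).$$
Sum over $w=2^{-k}v$, $k\ge1$, and use $\|\mu_{\tau_v}\|\le v+|\Delta_{\tau_v-1}|$. ∎

Let $\Gamma(\nu)=\mathbb E\|\nu_{\tau_2}\|^\alpha$, so that $\Gamma(\nu)\le C(1+\|\nu\|)^\alpha$. For $K\subset\mathcal M$, let $K^\delta$ be the set of elements of $\mathcal M$ having a translate within distance $\delta$ of $K$.

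**Lemma 2.** *For every $\varepsilon>0$ there is a compact $K\subset\mathcal M\setminus\{0\}$ with the following property. For every $\delta>0$ there is $w_0>0$ such that, for all $\|\mu\|<w_0$ and $L\le\infty$,*
$$\mathbb E[\Gamma(\mu_{\tau_1});\ \tau_1<L,\ \mu_{\tau_1}\notin K^\delta]\le\varepsilon\,\Pi_L(\mu).$$

*Proof.* Write $\Pi=\Pi_L(\mu)$ and $E=\{\tau_1<L,\tau_2<\infty\}$. Lemma 1 gives $\mathbb E[\|\mu_{\tau_2}\|^{2q};E]\le C\Pi$. By the Markov property and Hölder's inequality, it suffices to obtain $\mathbb P(E,\mu_{\tau_1}\notin K^\delta)\le\varepsilon\Pi$ for arbitrary $\varepsilon\le1$.

Let $\operatorname{Sp}_R(\nu)=\sum_{|x-y|>R}\nu(x)\nu(y)$. We claim that for each $\theta>0$ there are $R$ and $w$ such that
$$\mathbb P(E,\ \operatorname{Sp}_R(\mu_{\tau_1})>\theta)\le\theta\Pi\qquad\text{whenever }\|\mu\|<w.\tag{3.1}$$
Take $w<1$ and $T\in\mathbb N$. Condition on $\mathcal F_{\tau_w}$ and write $\nu=\mu_{\tau_w}$. There are two cases.

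* If $E$ occurs and $\tau_1>\tau_w+T$, the mass grows by more than $1$ after time $\tau_w+T$. This has conditional probability at most $e_T\|\nu\|^q$, where $e_T=\mathbb E\sup_{n\ge T}|W_n-W_T|^q$. By (I1), $e_T\to0$.
* If $\tau_1\le\tau_w+T$, put $M_x=\max_{n\le T}W_n(\tau_w,x)$. Then
$$\operatorname{Sp}_{4T}(\mu_{\tau_1})\le\sum_{|x-y|>2T}\nu(x)\nu(y)M_xM_y.$$
In each term $M_x$ and $M_y$ are independent, so the sum has conditional $L^q$ norm at most $C\|\nu\|^2$. It exceeds $\theta$ with conditional probability at most $C\theta^{-q}\|\nu\|^{2q}$.

By Lemma 1 and Cauchy–Schwarz, the probability in (3.1) with $R=4T$ is at most $C(e_Tw^{q-r}+\theta^{-q}w^{2q-r})\Pi$. Choose $w$ small and then $T$ large. This proves (3.1).

Apply (3.1) with $\theta_j=2^{-j-1}\varepsilon$, $j\ge1$, obtaining thresholds $w_j$ and increasing radii $R_j$. By Lemma 1, choose $M$ with $\mathbb P(\tau_1<L,\|\mu_{\tau_1}\|>M)\le\varepsilon\Pi/2$. The set
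$$K=\{\nu\in\mathcal M:\ \tfrac12\le\|\nu\|\le M,\ \ \nu(|x|>R_1+2R_j)\le\theta_j\text{ for all }j\}$$
is compact. Choose $J$ with $\theta_J\le\delta$ and let $w_0=\min_{j\le J}w_j$.

Suppose $1\le\|\nu\|\le M$ and $\operatorname{Sp}_{R_j}(\nu)\le\theta_j$ for $j\le J$. By averaging, there are balls $B(x_j,R_j)$ whose complements have mass at most $\theta_j\le\frac14$. Each of them meets $B(x_1,R_1)$. Hence the restriction of $\nu$ to $B(x_1,R_1+2R_J)$, translated by $-x_1$, lies in $K$. Thus $\nu\in K^\delta$, and a union bound finishes the proof. ∎

## 4. The renewal theorem

Let $\mathrm{Lip}_A$ be the set of translation-invariant $H:\mathcal M\to\mathbb R$ with $H(0)=0$ and
$$|H(\mu)-H(\nu)|\le A\|\mu-\nu\|(\|\mu\|+\|\nu\|)^{\alpha-1}.$$
This set is convex and invariant under the scalings $S_vH(\mu)=v^{-\alpha}H(v\mu)$. By Arzelà–Ascoli, every sequence in it has a subsequence converging uniformly on compact sets.

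Call $H$ *harmonic below $v_0$* if $H(\mu)=\mathbb EH(\mu_{\tau_v})$ for all $\mu$ and all $v\le v_0$. By Lemma 1 and dominated convergence, this property passes to limits in $\mathrm{Lip}_A$. If $H\in\mathrm{Lip}_A$ is harmonic below $2$, then $|H|\le A\Gamma$.

Let $\mathcal H$ be the vector space of functions in $\bigcup_A\mathrm{Lip}_A$ that are harmonic below every level. Conditioning on the first step shows that $H(\mu)=\mathbb EH(\mu_1)$ for $H\in\mathcal H$. If $F\in\mathrm{Lip}_A$ is harmonic below $1$, then $S_vF$ is harmonic below $1/v$, so all its limit points as $v\to0$ lie in $\mathcal H$.

### A positive homogeneous harmonic function

A *cutoff* is a nonzero, nondecreasing Lipschitz function $\phi:[0,\infty)\to[0,1]$ vanishing on $[0,1]$.

Suppose that functions $f_x\ge0$ on a $\sigma$-finite measure space satisfy $m(f_x>u)\le Cu^{-\alpha}$ for all $x$ and $u>0$. Put $f_\mu=\sum_x\mu(x)f_x$. Integrating the tail bound gives $\int_Ef_\mu\,dm\le C\|\mu\|\,m(E)^{1-1/\alpha}$. Taking first $E\subset\{f_\mu\ge1\}$ and then $E=\{f_{\mu+\nu}\ge1\}$ yields
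$$m(f_\mu\ge1)\le C\|\mu\|^\alpha,\qquad\int|\phi(f_\mu)-\phi(f_\nu)|\,dm\le C\|\mu-\nu\|(\|\mu\|+\|\nu\|)^{\alpha-1}.\tag{4.1}$$

By (I1) and (4.1), the function
$$\Phi(\mu)=\mathbb E\phi(W^\mu)$$
lies in some $\mathrm{Lip}_A$. It is harmonic below $1$ by the strong Markov property. By the lower bound in (I1), any limit point $H_0$ of $S_v\Phi$ satisfies $H_0(\mu)\ge c\max_x\mu(x)^\alpha$. Let $h$ be a limit point of $T^{-1}\int_0^TS_{e^t}H_0\,dt$ as $T\to\infty$. Then
$$h\in\mathcal H,\qquad h(v\mu)=v^\alpha h(\mu),\qquad h>0\text{ on }\mathcal M\setminus\{0\}.$$

**Lemma 3.** *(a) For every $H\in\mathcal H$, the ratio $H/h$ is bounded.*

*(b) For every $\varepsilon>0$ there is a compact $K\subset\mathcal M\setminus\{0\}$ such that, for all $\mu$ and $\delta>0$,*
$$\liminf_{v\to\infty}\mathbb E[h(\mu_{\tau_v});\ \mu_{\tau_v}/v\in K^\delta]\ge(1-\varepsilon)h(\mu).$$

*Proof.* By (4.1) with $f_x=\sup_nW_n(x)$, the function $v^\alpha\mathbb P(\tau_v<\infty)$ is bounded. Let $B(\mu)$ be its upper limit as $v\to\infty$. Since $r>\alpha$, we have $\limsup_vv^\alpha\Pi_\infty(\mu/v)\le B(\mu)$. Lemma 2 applied to $\mu/v$ therefore gives
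$$\limsup_{v\to\infty}v^\alpha\,\mathbb E[\Gamma(\mu_{\tau_v}/v);\ \mu_{\tau_v}/v\notin K^\delta]\le\varepsilon B(\mu).\tag{4.2}$$
Take $\varepsilon=\frac12$, and $\delta$ so small that $\Gamma\le Ch$ on $K^\delta$. We have $\mathbb E\Gamma(\mu_{\tau_v}/v)\ge2^\alpha\mathbb P(\tau_{2v}<\infty)$ and $v^\alpha\mathbb Eh(\mu_{\tau_v}/v)=h(\mu)$. Hence $B\le B/2+Ch$, that is, $B\le Ch$.

Part (b) now follows from (4.2) and $h\le C\Gamma$. For (a), Lemma 1 gives $|H(\mu)|\le A\,\mathbb E\|\mu_{\tau_v}\|^\alpha\le Cv^\alpha\Pi_\infty(\mu/v)$ for large $v$. Let $v\to\infty$. ∎

### Uniqueness

**Proposition 4.** $\mathcal H=\mathbb Rh$.

*Proof.* Fix two points $0<s_0<s_1$ in the support of $\xi$. Call a state *reachable* from $\nu$ if it is obtained by finitely many maps $\mu\mapsto\chi\cdot(\mu P)$ with $\chi:\mathbb Z^d\to\{s_0,s_1\}$. Let $H\in\mathcal H$, $M=\sup H/h$ and $D=Mh-H\ge0$.

*Step 1: the supremum is attained after rescaling.* Choose $\mu^j$ with $D(\mu^j)/h(\mu^j)\to0$. By harmonicity of $D$ and Lemma 3(b) with $\varepsilon=\frac13$, there are $v_j$ such that
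$$D(\mu^j)\ge\tfrac12h(\mu^j)\inf_{\nu\in K^{1/j}}\frac{S_{v_j}D(\nu)}{h(\nu)}.$$
So the infima tend to $0$. By compactness, along a subsequence $S_{v_j}D\to\tilde D\in\mathcal H$, where $\tilde D\ge0$ and $\tilde D(\nu)=0$ for some $\nu\ne0$. After a translation, $\nu$ is supported on even sites.

Since $\mathbb E\tilde D(\nu_1)=0$ and $\tilde D$ is continuous, $\tilde D$ vanishes on the support of the law of $\nu_1$. This support contains every $\chi\cdot(\nu P)$: prescribe finitely many weights approximately, and bound the remaining mass by Markov's inequality. By iteration, $\tilde D$ vanishes at all states reachable from $\nu$.

*Step 2: a trap.* Let $\chi=s_1$ on a large cube and $\chi=s_0$ elsewhere, and let $\mathcal T\mu=\chi\cdot(\mu P)$. This operator is self-adjoint for $\langle\mu,\mu'\rangle=\sum\mu\mu'/\chi$. It is a finite-rank perturbation of $s_0P$, so its essential spectrum lies in $[-s_0,s_0]$. Testing on the indicator of the cube shows that its norm $\gamma$ exceeds $s_0$ if the cube is large.

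By Perron–Frobenius, $\gamma^2$ is a simple isolated eigenvalue of $\mathcal T^2$ on the even sites, with an eigenfunction $\psi>0$ normalized by $\langle\psi,\psi\rangle=1$. So for $\mu\in\ell^1$ supported on even sites,
$$\gamma^{-2n}\mathcal T^{2n}\mu\to\langle\mu,\psi\rangle\psi\tag{4.3}$$
in $\ell^2$. Write $\mathcal T^2=(s_0P)^2+\mathcal R$, where the matrix $\mathcal R$ has finitely many nonzero entries. Then
$$\mathcal T^{2n}=(s_0P)^{2n}+\sum_{k<n}(s_0P)^{2k}\,\mathcal R\,\mathcal T^{2(n-1-k)}.$$
Since $s_0<\gamma$, dominated convergence shows that (4.3) holds in $\ell^1$, and that the operators $\gamma^{-2n}\mathcal T^{2n}$ are uniformly bounded there.

Fix an even site $x$ outside the cube. Multiplying $\psi(x)$ by $s_1/s_0$ turns $\psi$ into a vector whose inner product with $\psi$ is
$$\theta_x=1+(s_1/s_0-1)\psi(x)^2/s_0>1.$$
Let $0\le k\le J$. Starting from $\nu$, apply $J+1$ consecutive copies of $\mathcal T^{2n}$. In the last step of each of the first $k$ copies, change the weight at $x$ from $s_0$ to $s_1$. The resulting state $\nu^{n,k}$ is reachable. By (4.3),
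$$\nu^{n,k}/w_n\to\theta_x^k\psi,\qquad w_n=\langle\nu,\psi\rangle\gamma^{2n(J+1)}.$$
The uniform Lipschitz bound gives $S_{w_n}\tilde D(\theta_x^k\psi)\to0$. Since $\tilde D$ is a limit of rescalings of $D$, we conclude:

> $(*)$ For every $H\in\mathcal H$, $J$ and $\varepsilon>0$, there is $v>0$ with $(H/h)(v\theta_x^k\psi)\ge\sup(H/h)-\varepsilon$ for all $0\le k\le J$.

*Step 3: conclusion.* Let $G=H/h$. Apply $(*)$ to $S_{\theta_x}H-H$, whose ratio to $h$ is $G(\theta_x\,\cdot)-G$. Summing over $k$ gives
$$(J+1)\big(\sup[G(\theta_x\,\cdot)-G]-\varepsilon\big)\le2\sup|G|.$$
Hence $G(\theta_x\,\cdot)\le G$. The same argument for $-H$ gives equality. Since $\theta_x>1$ and $\theta_x\to1$ as $|x|\to\infty$, these numbers generate a dense subgroup of $(0,\infty)$. So the continuous function $G$ is scale invariant. Now $(*)$ for $H$ and $-H$ gives $\sup G=G(\psi)=\inf G$. ∎

**Proposition 5 (renewal theorem).** *If $F\in\mathrm{Lip}_A$ is nonnegative and harmonic below $1$, there is $c_F\ge0$ such that $S_vF\to c_Fh$ as $v\to0$, uniformly on compact sets.*

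*Proof.* Every limit point is a multiple of $h$. Suppose $S_{v_k}F\to ch$ with $c>0$ and $v_k\to0$. Take $\varepsilon<c$ and $K$ from Lemma 3(b). Fix $k$ large and $\delta$ small so that $S_{v_k}F\ge(c-\varepsilon)h$ on $K^\delta$. With $u=v_k/v$,
$$S_vF(\mu)=u^\alpha\,\mathbb E[S_{v_k}F(\mu_{\tau_u}/u)]\ge(c-\varepsilon)\,\mathbb E[h(\mu_{\tau_u});\ \mu_{\tau_u}/u\in K^\delta].$$
Let $v\to0$ and then $\varepsilon\to0$. Every limit point is thus at least $ch$, so there is only one. ∎

**Proof of Theorem A.** Apply Proposition 5 to $\Phi$, with a cutoff equal to $1$ on $[1+\varepsilon,\infty)$. This gives
$$\limsup_uu^\alpha\mathbb P(W^\mu>u)\le(1+\varepsilon)^\alpha c_\Phi h(\mu)\le(1+\varepsilon)^\alpha\liminf_uu^\alpha\mathbb P(W^\mu>u).$$
Hence the limit exists and is a fixed multiple of $h(\mu)$, positive by (I1). ∎

From now on we normalize $h$ by
$$h(\mu)=\lim_{u\to\infty}u^\alpha\,\mathbb P(W^\mu>u).\tag{4.4}$$
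Then $h(\delta_0)=C_\beta$ and $c_\Phi=I_\phi:=\int\phi'(y)y^{-\alpha}dy$.

## 5. Proof of Theorem B

We first show that $h$ is strictly convex in each coordinate. By (4.4), $h(\mu)=\lim_{p\uparrow\alpha}\frac{\alpha-p}\alpha\mathbb E(W^\mu)^p$. For every $\varepsilon>0$ there is $c_\varepsilon>0$ such that, for $p$ near $\alpha$ and $X,Y\ge0$,
$$X^p+(X+2Y)^p-2(X+Y)^p\ge c_\varepsilon(Y^p-\varepsilon X^p).$$
Indeed, the left side is nonnegative. When the right side is positive, we may normalize $Y=1$ and use strict convexity on a compact range of $X$. Taking $X=W^\mu$ and $Y=sW_\infty(x)$, with $s>0$ and $x$ in the parity class of $\mu$, we get
$$h(\mu)+h(\mu+2s\delta_x)-2h(\mu+s\delta_x)\ge c_\varepsilon(C_\beta s^\alpha-\varepsilon h(\mu)).$$
This is positive for small $\varepsilon$.

Now let $0<\beta'<\beta$, and use primes for objects at $\beta'$. As functions of $\omega$, the weights $\xi$ and $\xi'$ are increasing, have the same mean, and cross once, at a value $s_*$. For a strictly convex $F$ with right derivative $\dot F$,
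$$F(\xi)-F(\xi')\ge\dot F(\xi')(\xi-\xi')\ge\dot F(s_*)(\xi-\xi'),$$
and the first inequality is strict when $\xi\ne\xi'$. So $\mathbb EF(\xi)>\mathbb EF(\xi')$. Replace the weights one at a time, passing to the limit with the Lipschitz bound. This yields
$$D(\nu):=h(\nu)-\mathbb E'h(\nu_1)=\mathbb Eh(\nu_1)-\mathbb E'h(\nu_1)>0\qquad(\nu\ne0).$$
The function $D$ is translation invariant, $\alpha$-homogeneous and continuous. By telescoping,
$$\sum_n\mathbb E'D(Z_n)\le h(\delta_0).\tag{5.1}$$

Take $K$ from Lemma 3(b) at $\beta'$ with $\varepsilon=\frac12$, and $\delta$ so small that $D\ge c$ on $K^\delta$. By that lemma, the $\beta'$-chain visits $vK^\delta$ with probability at least $cv^{-\alpha'}$ for all large $v$. For large $R$, the sets $R^kK^\delta$ are disjoint. For large $k$, the $k$-th set contributes at least $cR^{k(\alpha-\alpha')}$ to (5.1). Therefore $\alpha'>\alpha$. The last assertion of the theorem follows from (I1). ∎

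## 6. The tail of a block sum

In this section $\beta_2<\beta<\beta_c$. From now on $q$ denotes an exponent in $(1+\frac2d,\alpha)$, which may be taken as close to $\alpha$ as needed. The number $r$ stays fixed.

We first show that
$$\sum_{n,x}\mathbb P(Z_n(x)>u)\le Cu^{-\alpha}\qquad(u>0).\tag{6.1}$$
If $Z_n(x)>u$, then $\tau_w\le n<\tau_{2w}$ for some $w=2^ku$ with $k\ge0$. In that case $\|Z_{\tau_w}\|<2w$. By the Markov property and (2.2), the expected number of such $(n,x)$ is at most
$$C(w/u)^q\,\mathbb P(\tau_w<\infty)\le Cu^{-\alpha}2^{-k(\alpha-q)}.$$
Summing over $k$ proves (6.1).

By (6.1) and (4.1), with $m$ the product of $\mathbb P$ and counting measure, the function
$$\Psi(\mu)=\sum_{n\ge0}\sum_x\mathbb E\phi(\mu_n(x))$$
lies in some $\mathrm{Lip}_A$. It is harmonic below $1$, because no term with $n<\tau_1$ contributes. So Proposition 5 applies. As in the proof of Theorem A, $G_\beta$ exists, and it is positive by (I1). Moreover $c_\Psi=I_\phi G_\beta/C_\beta$.

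Fix $\delta_0>0$ with $2dr\delta_0<r-\alpha$.

**Proposition 6.** *Let $u\to\infty$ and $L\asymp u^{\delta_0}$. Let $Q$ be the set of even sites in a cube of side $2L^2$, and put $V=L|Q|$ and $Y=\sum_{x\in Q}(W_L(x)-1)$. Then $Y\ge-|Q|=-o(u)$,*
$$\mathbb P(|Y|>w)\le CVw^{-\alpha}\ \text{ for all }w>0,\qquad\text{and}\qquad\mathbb P(Y>u)\sim c_\beta Vu^{-\alpha}.$$

*Proof.* Put $\mu=\mathbf 1_Q/u$, $\pi=Vu^{-\alpha}$ and $\ell=\lfloor\sqrt L\rfloor$.

By time reversal, $u\mu_n(x)$ is stochastically dominated by $\xi W_{n-1}$, with independent factors. The two laws are equal if $x$ has the parity of $n$ and is at distance more than $n$ from the complement of the cube. Uniformly in $n\le2L$, both the number of such $x$ and the size of the support of $\mu_n$ are $\sim|Q|$.

Apply (M2) to the differences $(\mu_{n-1}P)(x)\eta_{n,x}$. For $s\le s'\le2L$ we get
$$\mathbb P\Big(\max_{s\le n\le s'}\big|\|\mu_n\|-\|\mu_s\|\big|>w\Big)\le C(s'-s)|Q|(uw)^{-\alpha}.\tag{6.2}$$
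This contains the stated upper bound.

*(a) Applying the renewal theorem.* Fix $v\le\frac12$, and let $\tau=\tau_v$ and $J=\mathbb E[h(\mu_\tau);\tau\le L]$. For large $u$,
$$\Pi_{L+1}(\mu/v)\le Cv^{-\alpha}\pi,\tag{6.3}$$
with $C$ independent of $v$. Indeed, in the supremum defining $\Pi$, use (6.2) when $wv\ge3\|\mu\|$. For smaller $w$, use $w^r\le(3|Q|/uv)^r=o(u^{-\alpha})$. By Lemma 1 it follows that $\mathbb E[1+\|\mu_\tau\|^\alpha;\tau\le L]=O(\pi)$ for fixed $v$.

Let $F\in\{\Phi,\Psi\}$ and $\varepsilon>0$, and take $K$ from Lemma 2. We have $|S_vF-c_Fh|\le C\Gamma$ everywhere. For small $v$ and $\delta$, Proposition 5 gives $|S_vF-c_Fh|\le\varepsilon$ on $K^\delta$. Fix such $v$ and $\delta$. Lemma 2 for $\mu/v$, together with (6.3), gives for large $u$
$$\big|\mathbb E[F(\mu_\tau);\tau\le L]-c_FJ\big|\le C\varepsilon\pi,\tag{6.4}$$
with $C$ independent of $\varepsilon$.

*(b) The functional $\Psi$.* By Hölder's inequality, (2.2) and (I1),
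$$u^\alpha\,\mathbb E|\phi(\xi W_n/u)-\phi(\xi W_\infty/u)|\le Cu^{\alpha-1}\|W_\infty-W_n\|_q\,\mathbb P(\xi W^*>u)^{1-1/q}\le C(u^{\alpha-q}n^{-\kappa_q})^{1/q}.$$
For $q$ close to $\alpha$, this tends to $0$ uniformly in $n\ge\ell$. Also $u^\alpha\mathbb E\phi(\xi W_\infty/u)\to\mathbb E[\xi^\alpha]C_\beta I_\phi$, by Theorem A and dominated convergence. Times $n\le\ell$ contribute only $O(\ell|Q|u^{-\alpha})$ to the next sum, so
$$\Sigma(s):=\sum_{n\le s}\sum_x\mathbb E\phi(\mu_n(x))\sim\mathbb E[\xi^\alpha]C_\beta I_\phi\,\pi\qquad\text{for }s\in\{L,L+\ell\}.$$
By the Markov property, $\phi(y)\le y^q$ and (2.2),
$$\Sigma(L)\le\mathbb E[\Psi(\mu_\tau);\tau\le L]\le\Sigma(L+\ell)+C\ell^{-\kappa_q}\,\mathbb E[\|\mu_\tau\|^q;\tau\le L].$$
The last term is $o(\pi)$. So (6.4) and the value of $c_\Psi$ give $|J-c_\beta\pi|\le C\varepsilon\pi$ for large $u$.

*(c) The functional $\Phi$.* We have
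$$\mathbb E\phi(\|\mu_L\|)=\mathbb E[\phi(\|\mu_L\|);\tau\le L],\qquad\mathbb E[\Phi(\mu_\tau);\tau\le L]=\mathbb E[\phi(W^\mu);\tau\le L].$$
These two quantities differ by $o(\pi)$. Indeed, by (6.2), replacing $\|\mu_L\|$ by $\|\mu_{L+\ell}\|$ costs at most $Cw\,\mathbb P(\tau\le L)+C\ell|Q|(uw)^{-\alpha}$ for any $w>0$, which makes the cost $o(\pi)$. Replacing $\|\mu_{L+\ell}\|$ by $W^\mu$ costs at most
$$C\,\mathbb E[\|\mu_\tau\|;\tau\le L]\sup_{k\ge\ell}\mathbb E|W_\infty-W_k|=o(\pi).$$

Since $\varepsilon$ was arbitrary, (a)–(c) give $\mathbb E\phi((Y+|Q|)/u)\sim c_\beta I_\phi\pi$. Let $\phi$ approach $\mathbf 1_{(1,\infty)}$. As $|Q|=o(u)$ and $u$ may be replaced by any constant multiple, the asymptotics for $\mathbb P(Y>u)$ follow. ∎

## 7. Convergence of the noise

Let $\beta\in[\beta_2,\beta_c)$. For an array $k$ on $\mathbb N\times\mathbb Z^d$, define
$$\mathcal X_n(k)=\frac1{b_n}\sum_zk(z)\,\eta_zW_\infty(z),\qquad[k]_q=\frac1N\sum_z|k(z)|^q.$$
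We use two tools. The first is that, uniformly in $k$,
$$\mathbb P(|\mathcal X_n(k)|>\varepsilon)\le C_\varepsilon\big([k]_\alpha+o(1)[k]_q\big).\tag{7.1}$$
For $\alpha<2$ this is (M2). For $\alpha=2$, split $W_\infty$ at level $N$ and apply (M1), using $\mathbb E(W_\infty\wedge N)^2\le C\log N$ and $\mathbb E(W_\infty-N)_+^q\le CN^{q-2}$.

For the second, call $R_n$ *negligible* if there is $c>0$ such that
$$\mathbb E|R_n|^q\le C_qNn^{-c}\quad\text{for all }q<\alpha\text{ close to }\alpha.$$
Then $R_n/b_n\to0$ in probability, since $b_n\ge N^{1/\alpha}$.

Call $z=(t,x)$ *even* if $t+|x|$ is even. The weights at even and odd sites never appear on the same path, so the even and odd parts of $\mathcal X_n$ are independent.

**Proposition 7.** *Let $g\in C_c([0,\infty)\times\mathbb R^d)$ and $k_n(t,x)=g(t/n,x/\sqrt n)\mathbf 1_{(t,x)\text{ even}}$. Then $\mathbb Ee^{i\mathcal X_n(k_n)}\to\exp\big(\frac12\int\Lambda(g)\big)$. The same holds for odd sites.*

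*Proof for $\beta>\beta_2$.* Take $u=b_n$ and $L=\lfloor u^{\delta_0}\rfloor$. Since $b_n\le n^{d/2}$ and $2d\delta_0<1$, we have $L^2=o(\sqrt n)$. Place cubes $D$ of side $2L^2$ periodically, with period $2L^2+2L$. For each block $B=(jL,(j+1)L]\times D$ put
$$Y_B=\sum_{x\in D:\ (jL,x)\text{ even}}(W_L(jL,x)-1).$$
These are independent copies of the variable $Y$ of Proposition 6. Let $g_B$ be the value of $g(t/n,x/\sqrt n)$ at some point of $B$. By (2.1),
$$\sum_Bg_BY_B=\sum_zk_n'(z)\,\eta_zW_{m(z)}(z),$$
where $m(z)\in[0,L)$ is the time remaining in the slab containing $z$. The array $k'_n$ is bounded and supported on $O(N)$ even sites. It equals $g_B$ at the even sites of $B$ whose distance from $D^c$ exceeds $L$. Hence $[k_n'-k_n]_\alpha\to0$.

By (M1) and (2.2), replacing $W_{m(z)}$ by $W_\infty$ gives an error with $q$-th moment at most $CNL^{-1}\sum_{m<L}(1+m)^{-\kappa_q}$, which is negligible. With (7.1), this shows that
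$$\mathcal X_n(k_n)-b_n^{-1}\sum_Bg_BY_B\to0\quad\text{in probability.}$$

Since $\mathbb EY=0$, integration by parts and Proposition 6 give, locally uniformly in $\theta$,
$$\mathbb Ee^{i\theta Y/b_n}=1+\frac VN\big(\Lambda(\theta)+o(1)\big).$$
Here dominated convergence applies with the bound $C\min(y,1)y^{-\alpha}$, and the negative values of $Y$ do not contribute to the limit because $Y\ge-o(b_n)$. Each period cell has volume $\sim2V$. Multiplying over the blocks therefore gives $\exp(\frac12\int\Lambda(g))$ in the limit.

*Proof for $\beta=\beta_2$.* We use truncation and homogenization, as in [CN]. Fix a small $\varepsilon>0$ and put
$$u=N^{1/2-\varepsilon},\qquad\ell=\lfloor N^{\varepsilon/(d+1)}\rfloor,\qquad X_z=W_\ell(z)\wedge u.$$
Replacing $W_\infty$ by $W_\ell$ gives a negligible error, by (M1) and (2.2). By (I1),
$$\mathbb E(W_\ell\wedge\sqrt N-W_\ell\wedge u)^2\le C\varepsilon\log N,\qquad\mathbb E(W_\ell-\sqrt N)_+\le CN^{-1/2}.$$
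So replacing $W_\ell(z)$ by $X_z$ changes the normalized sum by at most $C\sqrt\varepsilon+o(1)$ in $L^1$.

Next, $\|W_\ell\wedge u-W_\infty\wedge u\|_2^2\le Cu^{2-q}\ell^{-\kappa_q}\to0$ for $q$ near $2$. Theorem A then gives $\mathbb EX_z^2\sim2C_\beta\log u$. Also $\mathbb EX_z^4\le Cu^2$.

The martingale $b_n^{-1}\sum k_n(z)\eta_zX_z$ has bracket $b_n^{-2}\operatorname{Var}(\xi)\sum k_n(z)^2X_z^2$. The mean of the bracket tends to $(1-2\varepsilon)\frac{\sigma^2}2\int g^2$. Since the $X_z$ have dependence range $O(\ell)$, its variance is at most $C\ell^{d+1}u^2/N\to0$. The fourth moments of the increments sum to at most $Cu^2/N\to0$. Apply the martingale central limit theorem [HH, Corollary 3.1] and let $\varepsilon\to0$. ∎

By (7.1), Proposition 7 extends to $g\in L^\alpha$ and to arrays $k_n$ with $\sup_n[k_n]_q<\infty$, provided $g$ and $k_n$ are approximated arbitrarily well by functions in $C_c$ and their discretizations, in $L^\alpha$ and in $\limsup_n[\,\cdot\,]_\alpha$ respectively. We then say that $k_n$ has *profile* $g$ on the given parity class.

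## 8. Proof of Theorem C

### The partition function field

Let $f_n(x)=f(x/\sqrt n)$. If $e:\mathbb Z^d\to[0,\infty)$ satisfies $\|e\|\le C$ and $\sup e\le Ct^{-d/2}$, then Young's inequality, applied in both orders, gives
$$\sum_y(|f_n|*e)(y)^q\le C\|e\|\,n^{d/2}\min\big(1,(n/t)^{1+\kappa_q}\big).\tag{8.1}$$
Take $s=0$; other values of $s$ only shift time. With $M=\lfloor nT\rfloor$, formula (2.1) reads
$$\sum_xf_n(x)(W_M(x)-1)=\sum_{t,y}k_n(t,y)\,\eta_{t,y}W_{M-t}(t,y),\qquad k_n(t,y)=\mathbf 1_{t\le M}(f_n*p_t)(y).$$
If $T<\infty$, replacing $W_{M-t}$ by $W_\infty$ gives an error with $q$-th moment at most $Cn^{d/2}\sum_{j\le M}(1+j)^{-\kappa_q}$, which is negligible.

The array $k_n$ has profile $\mathbf 1_{t<T}\,\rho_t*f$ on each parity class. Indeed, it is bounded and converges locally by the central limit theorem. The bound (8.1) controls $[k_n]_q$ and the large times, and the Gaussian tails of $p_t$ control $|y|\gg\sqrt n$. Proposition 7 for the two independent parity classes gives the stated limit. Joint convergence follows by linearity and the Cramér–Wold device.

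### Part (i)

By (2.1),
$$W_\infty-W_n=\sum_{t>n}\sum_y(Z_nP^{t-n})(y)\,\eta_{t,y}W_\infty(t,y).$$
Let $m=\lfloor n^{1/4}\rfloor$. We have
$$Z_nP^{t-n}-Z_mP^{t-m}=\sum_{m<j\le n}\sum_x(Z_{j-1}P)(x)\,\eta_{j,x}\,p_{t-j}(\cdot-x).$$
Let $R_n$ be the error in $n^{d/2}(W_\infty-W_n)$ caused by replacing $Z_nP^{t-n}$ with $Z_mP^{t-m}$. Applying (M1) twice and then (2.2),
$$\mathbb E|R_n|^q\le Cn^{dq/2}\sum_{m<j\le n}j^{-1-\kappa_q}(n+1-j)^{-\kappa_q}\le CN\Big(m^{-\kappa_q}+\frac1n\sum_{i\le n}i^{-\kappa_q}\Big).$$
In the last step we split at $j=n/2$ and used $n^{dq/2-\kappa_q}=N$. So $R_n$ is negligible.

Put $k_n(t,y)=n^{d/2}p_t(y)\mathbf 1_{t>n}$ and $k^x_n(t,y)=n^{d/2}p_{t-m}(y-x)\mathbf 1_{t>n}$. By the local central limit theorem, $[k_n^x-k_n]_\alpha\to0$ uniformly over $x$ in the support of $Z_m$, and the quantities $[\,\cdot\,]_q$ stay bounded. The same holds for the convex combination $\sum_xZ_m(x)k^x_n/W_m$. Applying (7.1) conditionally on $\mathcal F_m$, we obtain
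$$a_n(W_\infty-W_n)-W_m\,\mathcal X_n(k_n)\to0\quad\text{in probability.}$$

The array $k_n$ lives on even sites, where it has profile $2\cdot\mathbf 1_{t>1}\rho_t$. Since $\frac12\Lambda(2\theta)=\Lambda(2^{1-1/\alpha}\theta)$, Proposition 7 gives $\mathcal X_n(k_n)\Rightarrow X$. This convergence is mixing because $\mathcal X_n(k_n)$ is independent of $\mathcal F_n$. Finally, $W_m/W_n\to1$ and $W_\infty/W_n\to1$ almost surely, and $\log(1+y)\sim y$ as $y\to0$. This proves (i).

### The logarithmic field

It remains to compare the two fields in (ii). A comparison of this kind is due to [JN]. We give a proof under our hypotheses, including $T=\infty$. It needs negative moments, which we obtain by adapting Talagrand's concentration method (compare [CH]).

**Lemma 8.** $\sup_m\mathbb EW_m^{-k}<\infty$ *for every* $k>0$.

*Proof.* The function $F=\log W_m$ is convex in the variables $\omega_z$ with $z=(t,y)$, $|y|\le t\le m$. Its partial derivatives are $\beta\pi_z$, where $\pi_z=Z_t(y)W_{m-t}(z)/W_m\in[0,1]$.

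Let $R=\sum_z(|\omega_z|-\log t)_+$. For all $k,k'$ we have $\mathbb Ee^{k(|\omega|-\log t)_+}\le1+Ct^{-k'}$. So $R$ has all exponential moments, uniformly in $m$. By (2.2), $\mathbb E\sum_z(W_m\pi_z\log t)^q\le C$. Also $\inf_mW_m>0$ almost surely. Hence there is $A$, independent of $m$, such that
$$G=\Big\{F-\beta R\ge-A,\ \ \sum_z(\pi_z\log t)^2\le A^2\Big\}$$
has probability at least $\frac12$. For $\omega'\in G$ and any $\omega$, convexity gives
$$(F+\beta R)(\omega)\ge-A-2\beta\sum_z\pi_z(\omega')\log t\ \mathbf 1_{\omega_z\ne\omega'_z}.$$
So for $s>A$, every point of $G$ has convex distance at least $(s-A)/(2\beta A)$ from $E=\{F+\beta R\le-s\}$. Here the convex distance is
$$d(\omega',E)=\sup_{\sum c_z^2\le1}\ \inf_{\omega\in E}\sum_zc_z\mathbf 1_{\omega_z\ne\omega_z'}.$$
Talagrand's inequality [T, Theorem 4.1.1] states that $\mathbb P(E)\,\mathbb P(d(\cdot,E)\ge y)\le e^{-y^2/4}$. Thus $F+\beta R$ has a Gaussian lower tail, uniformly in $m$. Apply Cauchy–Schwarz to $W_m^{-k}=e^{-k(F+\beta R)}e^{k\beta R}$. ∎

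By Fatou's lemma, the bound also holds for $W_\infty$.

Again take $s=0$ and $M=\lfloor nT\rfloor$. Choose $\delta>0$ with $(1-\delta)\alpha>1$, and an even integer $m\sim n^{1-\delta}$. With $\Delta=W_M/W_m-1$, at each site $x$ we have
$$\log W_M-W_M=\underbrace{\log W_m-W_m}_{A_1}+\underbrace{\log(1+\Delta)-\Delta}_{A_2}+\underbrace{(W_m^{-1}-1)(W_M-W_m)}_{A_3}.$$
Let $F_i=\sum_xf_n(x)A_i(x)$. We show that $(F_i-\mathbb EF_i)/b_n\to0$ in probability for each $i$. Throughout, we remove factors of $W^{-1}$ and $\log W$ by Lemma 8 and Hölder's inequality, using an exponent $q'\in(q,\alpha)$.

*First term.* Resample $\xi_z$ at $z=(t,y)$, and call the new values $\tilde\xi_z$ and $F_1^z$. This changes $W_m(x)$ by $(Z^x_{t-1}P)(y)(\tilde\xi_z-\xi_z)W_{m-t}(z)$, a product of independent factors. By (I2),
$$\|F_1-F_1^z\|_q\le C(|f_n|*\bar p_t)(y).$$
Apply (M1) to the Doob martingale of $F_1$, and then Jensen's and Young's inequalities:
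$$\mathbb E|F_1-\mathbb EF_1|^q\le2\sum_z\mathbb E|F_1-F_1^z|^q\le Cmn^{d/2}.$$
This is negligible.

*Second term.* We have $|A_2|\le C|\Delta|^q(1+|\log(1+\Delta)|)$. By (2.2),
$$b_n^{-1}\mathbb E|F_2|\le Ca_n\|W_M-W_m\|_{q'}^q\le Cn^{\kappa_\alpha/\alpha}\,m^{-q\kappa_{q'}/q'}.$$
This tends to $0$ for $q,q'$ close to $\alpha$, because $(1-\delta)\alpha>1$.

*Third term.* Here $\mathbb EF_3=0$. By (2.1) and (M1), conditionally on $\mathcal F_m$,
$$\mathbb E|F_3|^q\le C\sum_{j\ge1}\sum_y\mathbb E|K(j,y)|^q,\qquad K(j,y)=\sum_xf_n(x)(W_m(x)^{-1}-1)(Z^x_mP^j)(y).$$
Write $K=K_1+K_2$, where $K_1$ is obtained by replacing $(Z_m^xP^j)(y)$ with $W_m(x)p_j(y-x)$:
$$K_1(j,y)=\sum_xf_n(x)\,p_j(y-x)\,(1-W_m(x)).$$
By (2.1) and (M1), $\mathbb E|K_1(j,y)|^q\le Cm\sum_x|f_n(x)|^qp_j(y-x)^q$. The sum over $j,y$ is at most $Cmn^{d/2}$.

By (I2), $\|K_2(j,y)\|_q\le C(|f_n|*e_j)(y)$, where
$$e_j(y)=\sum_{x'\text{ even}}\bar p_m(x')\,|p_j(y-x')-p_j(y)|.$$
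The standard bound $\|p_j(\cdot-x')-p_j\|\le C|x'|/\sqrt j$ for even $x'$ gives $\|e_j\|\le C\min(1,\sqrt{m/j})$. Also $\sup e_j\le Cj^{-d/2}$. By (8.1),
$$\sum_{j,y}\mathbb E|K_2(j,y)|^q\le CN\sqrt{m/n}.$$
So $F_3$ is negligible. This completes the proof of Theorem C. ∎
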